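\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ham}{\mathrm{Ham}}
\newcommand{\tham}{\widetilde{\mathrm{Ham}}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Mas}{\operatorname{Mas}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Continuous quasi-morphisms for symplectic maps of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
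\maketitle

\begin{abstract}
We study homogeneous quasi-morphisms on the group of Hamiltonian homeomorphisms which are $C^0$-continuous and Lipschitz for Hofer's metric. We show that for $\CP^n$, $n\ge2$, they form a space of the largest possible dimension, the continuum. The same holds, in real dimension at least four, for all monotone toric manifolds, all del Pezzo surfaces, all Grassmannians and all Fano complete intersections of index at least two. The quasi-morphisms come from a filtration of the Floer complex which mixes the action with a $p$-adic valuation.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Quasi-morphisms on groups of Hamiltonian homeomorphisms}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Write $\ham(M)$ for its group of Hamiltonian diffeomorphisms, and $\cH(M)$ for the $C^0$-closure of $\ham(M)$ in the group of homeomorphisms. A real function $\mu$ on a group is a \emph{homogeneous quasi-morphism} if $\mu(fg)-\mu(f)-\mu(g)$ is bounded and $\mu(f^m)=m\mu(f)$ for all $m\in\Z$. We denote by $\cQ(M)$ the space of $C^0$-continuous homogeneous quasi-morphisms on $\cH(M)$ whose restriction to $\ham(M)$ is Lipschitz for Hofer's metric. Since $\cH(M)$ is separable, $\dim\cQ(M)\le2^{\aleph_0}$.

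Entov, Polterovich and Py \cite{EPP} constructed infinite-dimensional spaces of continuous homogeneous quasi-morphisms for symplectic balls and for compact oriented surfaces other than the sphere. They asked about the sphere and about higher dimensions. The sphere was settled by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}. For closed simply connected manifolds of higher dimension, the results known to us provide finitely many independent elements of $\cQ(M)$. Kawamoto \cite{Ka1,Ka2} treated quadrics and certain del Pezzo surfaces, and Kawamoto and Shelukhin \cite{KS} gave one non-zero element for $\CP^n$, $n\ge2$.

Our first result concerns projective space, with lines of area $1$.

\begin{theorem}\label{thm-cpn}
For every $n\ge2$ one has $\dim\cQ(\CP^n)=2^{\aleph_0}$. Moreover, if $B\subset\CP^n$ is a standard ball whose capacity lies strictly between $\frac{n}{n+1}$ and $1$, the restrictions of these quasi-morphisms to the compactly supported group $\cH(B)$ still span a space of dimension $2^{\aleph_0}$.
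\end{theorem}

For $n\ge2$ the second assertion contains the theorem of \cite{EPP} on balls, with quasi-morphisms which extend to the compactification.

We call $M$ \emph{monotone} if $[\omega]=\kappa c_1(M)$ with $\kappa>0$. Fano manifolds always carry a monotone K\"ahler form below, and their \emph{index} is the divisibility of $c_1$. By the \emph{quantum algebra} of $M$ we mean its even quantum homology over $\C$, with all Novikov variables set to $1$.

\begin{theorem}\label{thm-main}
One has $\dim\cQ(M)=2^{\aleph_0}$ for each of the following manifolds of real dimension at least four:
\begin{itemize}
\item[(a)] any monotone toric manifold;
\item[(b)] any monotone four-manifold;
\item[(c)] any flag manifold $G/P$ of index at least three, in particular any $G/P$ with $b_2=1$;
\item[(d)] any smooth Fano complete intersection of index at least two in a projective space;
\item[(e)] any monotone product $M_1\times M_2$, where $M_1$ is one of the above, and $M_2$ is simply connected, has torsion-free homology, and has $\C$ as a direct factor of its quantum algebra.
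\end{itemize}
\end{theorem}

The factor $M_2$ can be $S^2$ or any manifold from (a)--(d); for toric manifolds see \cite{Ga}. Cases (c) and (d) are instances of an arithmetic criterion. Note that the eigenvalues of quantum multiplication by an integral class are algebraic integers.

\begin{theorem}\label{thm-fano}
Let $M$ be a Fano manifold of complex dimension at least two with torsion-free homology. Let $c_1(M)=Nh$ with $h$ integral, and let $D$ be a smooth divisor in the class $kh$, where $1\le k<N$. Suppose that multiplication by $[D]$ on the quantum algebra has a simple eigenvalue which is neither zero nor an algebraic unit. Then $\dim\cQ(M)=2^{\aleph_0}$.
\end{theorem}

If $k\ge2$, any simple non-zero eigenvalue will do. The theorems are proved in Section~\ref{sec-examples}. We do not reach all Fano manifolds, let alone all closed symplectic manifolds; see Section~\ref{sec-open}.

Several earlier works are close to ours. Fukaya, Oh, Ohta and Ono \cite{FOOO} obtained uncountably many independent Hofer-Lipschitz quasi-morphisms for $S^2\times S^2$ and some other rational surfaces. They move a critical point of the disc potential by a bulk deformation, and this is the model for our Proposition~\ref{prop-torus}. The quasi-morphism of \cite{KS} compares characteristic $0$ with characteristic $2$. Divisibility of disc counts by powers of $2$ was exploited in $\CP^2$ by Tonkonog and Vianna \cite{TV}. Recently Jo and Kang \cite{JK} proved that, for many pairs $(M,D)$ as in Theorem~\ref{thm-fano}, a continuum of circle bundles around $D$ is heavy over $\Z$, and deduced infinite-dimensional quasi-flats in Hofer's metric. Proposition~\ref{prop-divisor} attaches a quasi-morphism to each of these circle bundles, by a different argument.

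\subsection{Detecting continuity}

The construction of Entov and Polterovich \cite{EP03} turns a field factor of quantum homology into a quasi-morphism on the universal cover $\tham(M)$. We run it over a $p$-adic field, declaring that multiplication by a uniformizer lowers the action by $s$. This gives homogeneous quasi-morphisms $\mu_s$ on $\tham(M)$, one for each $s>0$ (Section~\ref{sec-construction}).

\begin{theorem}\label{thm-cont}
Let $M$ be monotone and simply connected, with torsion-free homology and $n\ge2$. For all $s,s'>0$ the difference $\mu_s-\mu_{s'}$ descends to $\ham(M)$ and extends to an element of $\cQ(M)$.
\end{theorem}

The proof, given in Section~\ref{sec-cont}, reduces to a local bound by the following two facts. The first is due to Shtern.

\begin{proposition}[{\cite[Propositions 1.3 and 1.4]{EPP}}]\label{prop-shtern}
A homogeneous quasi-morphism on a topological group is continuous if it is bounded near the identity. A continuous homogeneous quasi-morphism on a dense subgroup extends to a continuous one on the whole group.
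\end{proposition}

\subsection{Applications to Hofer's geometry and to Lagrangian tori}

The next statement answers, for our manifolds, a question of Le Roux discussed in \cite[Section 1.4]{EPP}. For earlier cases see \cite{Ka1,KS}.

\begin{corollary}
Let $M$ be as in Theorem~\ref{thm-main} or~\ref{thm-fano}. For every $C>0$, the set of elements of $\ham(M)$ of Hofer norm greater than $C$ has non-empty $C^0$-interior.
\end{corollary}

\begin{proof}
Take a non-zero $\mu\in\cQ(M)$ with Lipschitz constant $1$. It is unbounded on $\ham(M)$, so the open set $\{|\mu|>C\}$ is non-empty.
\end{proof}

The proof of Theorem~\ref{thm-main} also gives the following, which for $S^2\times S^2$ is due to Fukaya, Oh, Ohta and Ono (see \cite{FOOO}).

\begin{corollary}\label{cor-tori}
Every manifold in (a) or (b) contains a continuum of pairwise disjoint non-displaceable Lagrangian tori.
\end{corollary}

\section{Quasi-morphisms from a valuation}\label{sec-construction}

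From now on $M$ satisfies the assumptions of Theorem~\ref{thm-cont}. Let $\K$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$, residue field $\F$ and valuation $v$, where $v(\varpi)=1$. Fix a character $b:H_2(M;\Z)\to\cO^\times$.

We use Floer theory on a monotone manifold with integer counts \cite{MS,Za}, twisted by $b$. For a non-degenerate Hamiltonian $H$, the complex $CF_*(H;\cO)$ is generated over $\cO[q^{\pm1}]$ by the capped one-periodic orbits $\bar x$, subject to
$$\bar x\#A=b(A)\,q^{-c_1(A)}\,\bar x,\qquad A\in\pi_2(M).$$
The action is $\cA(\bar x)=\int H\,dt-\int_{\rm cap}\omega$. The degree is normalized to be the Morse index when $H$ is small and autonomous. The variable $q$ raises the degree by $2$ and the action by $\kappa$. Each $CF_d$ has a finite basis of \emph{generators} $q^j\bar x$, unique up to units. The action $\cA(z)$ of a chain is the largest action of a generator appearing in it.

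The PSS map identifies the homology with the $b$-twisted quantum homology $QH_*(\cO)=H_*(M;\cO)[q^{\pm1}]$, whose unit $1$ has degree $2n$. We use the same notation over $\K$ and $\F$.

For $s>0$, define the \emph{level} of a chain $z=\sum\alpha_ix_i\in CF_d(H;\K)$, where the $x_i$ are generators, by
$$\ell_s(z)=\max_i\big(\cA(x_i)-s\,v(\alpha_i)\big).$$
Then $\exp\ell_s$ is a non-archimedean norm on a finite-dimensional space over the complete field $\K$. For a non-zero $a\in QH_d(\K)$ put
$$c_s(a,H)=\inf\{\ell_s(z): z\text{ is a cycle representing }a\}.$$
This is finite because the boundaries form a closed subspace.

The differential, the continuation maps and the pair-of-pants product have coefficients in $\cO$. So their usual action estimates, which hold generator by generator, also hold for $\ell_s$. We obtain:
\begin{itemize}
\item[(1)] $c_s(\alpha q^ja,H)=c_s(a,H)+j\kappa-s\,v(\alpha)$ for $\alpha\in\K^\times$.
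\item[(2)] $c_s(a,H)-c_s(a,G)\le\int_0^1\max(H_t-G_t)\,dt$. Hence $c_s$ extends to all Hamiltonians.
\item[(3)] For $H$ of zero mean, $c_s(a,H)$ depends only on the element $f\in\tham(M)$ generated by $H$, as does the filtered complex (see \cite{Us}). We then write $c_s(a,f)$.
\item[(4)] $c_s(a*a',H\#G)\le c_s(a,H)+c_s(a',G)$.
\item[(5)] For $a\in QH_{2n}$ one has $c_s(a,f^{-1})=-\inf\{c_s(a',f):a'\in QH_0,\ \Pi(a,a')=1\}$, where $\Pi$ is the Poincar\'e pairing.
\end{itemize}
For (5), recall that the complexes of $f$ and $f^{-1}$ are dual, with opposite actions, and that this duality induces $\Pi$ \cite{EP03}. A linear form on the cycles extends to all chains with the same norm, by the Hahn--Banach theorem over $\K$. So the quotient norms on the two homologies are dual, which is (5).

Call a non-zero idempotent $e\in QH_{2n}(\K)$ \emph{simple} if $e*QH_{2n}(\K)=\K e$. Fix one, and define the ring homomorphism $\theta:QH_{2n}(\K)\to\K$ by $e*a=\theta(a)e$. Since $QH_{2n}(\cO)$ is a finite $\cO$-algebra, $\theta$ maps it into $\cO$.

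\begin{lemma}\label{lem-qm}
The limit $\mu_s(f)=\lim_{m\to\infty}c_s(e,f^m)/m$ is a homogeneous quasi-morphism on $\tham(M)$, and $\mu_s(f)\le c_s(1,f)$. If $g$ is generated by $G$ of zero mean, then
\begin{equation}\label{eq-lip}
\int_0^1\min G_t\,dt\le\mu_s(gf)-\mu_s(f)\le\int_0^1\max G_t\,dt.
\end{equation}
\end{lemma}

\begin{proof}
We follow \cite{EP03}. Let $a'\in QH_0$ satisfy $\Pi(e,a')=1$, and write $e*a'=\alpha q^{-n}e$. Then $\alpha\,\Pi(1,q^{-n}e)=1$, so $\alpha$ does not depend on $a'$. By (4) and (1),
$$c_s(a',f)\ge c_s(e*a',f)-c_s(e,0)=c_s(e,f)-C$$
for a constant $C$. By (5), $c_s(e,f)+c_s(e,f^{-1})\le C$. Together with (4), this shows that $c_s(e,\cdot)$ is a quasi-morphism.

Next, (4) gives $c_s(e,f^m)\le c_s(e,0)+m\,c_s(1,f)$. Finally, $(gf)^mf^{-m}$ is a product of $m$ conjugates of $g$, so (2) gives \eqref{eq-lip}.
\end{proof}

For $F\in C^\infty(M)$ put $\zeta_s(F)=\lim_{t\to+\infty}c_s(e,tF)/t$. This is the mean of $F$ plus the value of $\mu_s$ on its time-one flow. Thus $\zeta_s$ is invariant under $\ham(M)$ and linear on Poisson-commuting functions. By (2) it is monotone and extends continuously to $C^0(M)$.

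We say that $\zeta_s$ is \emph{carried} by a compact set $X$ if $\zeta_s(F)=c$ whenever $F\equiv c$ on $X$. By invariance, such a set is non-displaceable.

\section{Proof of the continuity theorem}\label{sec-cont}

Since $\mu_s$ and $\mu_{s'}$ use different norms on $\K$, we compare both with the theory over the residue field.

Let $\bar c(a,f)$ be the usual spectral invariants over $\F$, and put $\gamma(f)=\bar c(1,f)+\bar c(1,f^{-1})$. Let $\dep(f)$ be the boundary depth over $\F$. It is the least number such that every boundary $z$ equals $\partial w$ for some $w$ with $\cA(w)\le\cA(z)+\dep(f)$. Both $\gamma$ and $\dep$ are defined on $\tham(M)$ and are $1$-Lipschitz for Hofer's length. The K\"unneth formula over a field gives, on $M\times M$,
\begin{equation}\label{eq-kunneth}
\gamma(f\times f^{-1})=2\gamma(f),\qquad\dep(f\times f^{-1})\ge\dep(f).
\end{equation}
See \cite{EP09,Us} for these facts, whose proofs are unaffected by the twisting.

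\subsection{Comparison with the residue field}

\begin{lemma}\label{lem-compare}
If $\dep(f)<s$, then $c_s(1,f)\le\bar c(1,f)+n\kappa$.
\end{lemma}

\begin{proof}
By continuity we may take $f$ non-degenerate. Put $\delta=\dep(f)$ and $E=\bar c(1,f)+n\kappa$. A non-zero class $a\in QH_{2n}(\F)$ involves only $q^0,\dots,q^n$, so $\bar c(a,0)\le n\kappa$. By the triangle inequality, every cycle of degree $2n$ over $\F$ is homologous to one of action at most $E$.

Let $z\in CF_{2n}(\cO)$ be a chain with $\cA(\partial z)\le E'$, where $E'\ge E-\delta$. We claim that, over $\cO$,
$$z=u+\partial w+\varpi z',\qquad\cA(u)\le E'+\delta,\qquad\cA(\partial z')\le E'+\delta.$$
Indeed, modulo $\varpi$ we have $\partial z=\partial u_1$ with $\cA(u_1)\le E'+\delta$. The cycle $z-u_1$ over $\F$ has the form $u_2+\partial w$ with $\cA(u_2)\le E$. Lift $u_1+u_2$ to a chain $u$ over $\cO$ involving the same generators, and lift $w$ arbitrarily. This defines $z'$, and $\varpi\,\partial z'=\partial z-\partial u$ gives the last inequality.

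Start from a cycle $z$ over $\cO$ representing $1$, with $E'=E-\delta$, and apply the claim $m$ times. We find that $z$ is homologous to
$$\sum_{j<m}\varpi^ju^{(j)}+\varpi^mz^{(m)},\qquad\cA(u^{(j)})\le E+j\delta.$$
The sum has level at most $E$, because $\delta<s$. The level of the last term tends to $-\infty$, since there are finitely many generators of degree $2n$.
\end{proof}

\subsection{$C^0$-small diffeomorphisms}

The argument below uses the doubling trick of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. A bound on $\gamma$ of this kind is due to Kawamoto \cite{Ka3}.

\begin{lemma}\label{lem-small}
For each $\eta>0$ there is a $C^0$-neighborhood $\mathcal U$ of the identity in $\ham(M)$ such that every $f\in\tham(M)$ lying over $\mathcal U$ satisfies
$$\dep(f)<\eta,\qquad\gamma(f)<2n\kappa+\eta.$$
\end{lemma}

\begin{proof}
Choose a small Darboux ball $B\subset M$ and an element $\Theta\in\tham(M\times M)$ of Hofer length less than $\eta/8$ which acts on $B\times B$ by $(x,y)\mapsto(y,x)$. To get $\Theta$, cut off a path of unitary maps. Choose a smaller concentric ball $B'$ and put $U=B'\times B'$.

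The manifold $M\times M$ is simply connected, of dimension at least $8$, and has torsion-free homology. By Smale's theorem \cite{Sm}, it has a Morse function $G$ whose number of critical points is the sum of the Betti numbers. After a diffeomorphism, all the critical points lie in $U$. Scale $G$ so that its oscillation is less than $\eta/4$, and so that its time-one flow $g$ has only these points as fixed points, with degrees equal to their Morse indices.

Put $\Upsilon=f\times\mathrm{id}$ and $\Psi=\Upsilon\Theta^{-1}\Upsilon^{-1}\Theta$. The Hofer length of $\Psi$ is less than $\eta/4$. If the time-one map of $f$ is $C^0$-small, so is that of $\Psi$, and the latter agrees with $f\times f^{-1}$ on $U$. Hence the time-one map of $\Xi=\Psi^{-1}(f\times f^{-1})$ is $C^0$-small and is the identity on $U$.

Now $g$ moves every point outside $U$ by a definite distance. So, if $\mathcal U$ is small enough, the fixed points of $\Xi g$ are exactly the critical points of $G$, and they are non-degenerate. Their number equals the rank of Floer homology. Therefore the differential vanishes and $\dep(\Xi g)=0$.

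The orbits of $\Xi$ through $U$ form a connected family, which we cap continuously. Consequently there are constants $\sigma$ and $d$ such that the generator $q^j\bar x$ of $\Xi g$ has action $\sigma+G(x)+j\kappa$ and degree $d+\operatorname{ind}x+2j$. Since $0\le\operatorname{ind}x\le4n$, the action of a generator of degree $4n$ exceeds that of a generator of degree $0$ by at most $4n\kappa+\eta/4$. By duality, $\gamma(\Xi g)\le4n\kappa+\eta/4$.

Finally, $\Xi g$ lies within Hofer distance $\eta/2$ of $f\times f^{-1}$, and \eqref{eq-kunneth} concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-cont}}

Take $\eta<\min(s,s',1)$ and a symmetric neighborhood $\mathcal U$ as in Lemma~\ref{lem-small}. For $f$ lying over $\mathcal U$, the three lemmas give
$$\mu_s(f)-\mu_{s'}(f)\le c_s(1,f)+c_{s'}(1,f^{-1})\le\gamma(f)+2n\kappa\le4n\kappa+1.$$
The same bound holds for $f^{-1}$. In particular, the homogeneous quasi-morphism $\mu_s-\mu_{s'}$ is bounded on the central subgroup $\pi_1(\ham(M))$. So it vanishes there and descends to $\ham(M)$. It is bounded on $\mathcal U$, and Proposition~\ref{prop-shtern} extends it continuously to $\cH(M)$. It is Hofer-Lipschitz by \eqref{eq-lip}. \qed

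\section{Examples of continuous quasi-morphisms}\label{sec-examples}

\subsection{Locating the functionals $\zeta_s$}

It suffices, in each case, to choose $\K$, $b$ and $e$ so that the following holds.

\medskip
\noindent$(\ast)$ \emph{For all small $s>0$, the functionals $\zeta_s$ are carried by pairwise disjoint compact sets $X_s$.}
\medskip

Indeed, let $s_0,\dots,s_m$ be distinct and small. Choose functions $F_i$, $1\le i\le m$, equal to $1$ on $X_{s_i}$ and to $0$ on the other sets $X_{s_j}$. The value of $\mu_{s_j}-\mu_{s_0}$ on the time-one map of $F_i$ is $\delta_{ij}$. So the elements $\mu_s-\mu_{s_0}\in\cQ(M)$, $s\ne s_0$, are linearly independent. We have two ways of checking $(\ast)$, both proved in Section~\ref{sec-proofs}.

First, let $L\subset M$ be a monotone Lagrangian torus with its standard spin structure. For $\beta\in H_2(M,L;\Z)$ of Maslov index two, let $n_\beta$ count the holomorphic discs in the class $\beta$ through a generic point of $L$. Let $y:H_2(M,L;\Z)\to\K^\times$ be a character inducing $b$ on $H_2(M;\Z)$, and put
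$$W(y)=\sum n_\beta\,y(\beta),\qquad\Omega(y)=\sum n_\beta\,y(\beta)\,\beta\in H_2(M,L;\K).$$
We call $y$ \emph{critical} if $\partial\Omega(y)=0$ in $H_1(L;\K)$. In this case the twisted Floer homology $HF(L,y)$ is a non-zero unital algebra over $QH(\K)$, on which $q\,\mathrm{PD}(c_1)$ acts as $W(y)$; see \cite{Au,BC} and \cite[Lemma 2.7]{She}.

Since $b$ takes unit values, $v(y(\beta))=\nu(\partial\beta)$ for a class $\nu\in H^1(L;\Z)$. In a Weinstein neighborhood of $L$, let $L_s$ be the graph of the constant one-form which changes the area of each class $\beta$ by $s\,\nu(\partial\beta)$.

\begin{proposition}\label{prop-torus}
If $y$ is critical and the simple idempotent $e$ acts non-trivially on $HF(L,y)$, then $\zeta_s$ is carried by $L_s$ for all small $s>0$. In particular, $(\ast)$ holds if some value of $y$ is not a unit.
\end{proposition}

Second, let $M$, $D$, $N$ and $k$ be as in Theorem~\ref{thm-fano}. Normalize $[\omega]=h$, so that $\kappa=1/N$. By Biran's theorem \cite{Bi}, an open dense subset of $M$ is a standard symplectic disc bundle over $D$, with fibres of area $1/k$. Let $\rho$ be the moment map of the fibrewise rotation, with $\rho=0$ on $D$. Extend it continuously to $M$ by the value $1/k$.

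\begin{proposition}\label{prop-divisor}
Let $b=1$, and let $e$ be a simple idempotent with $\lambda:=\theta(q[D])\ne0$. If
$$\rho_s:=\frac1N+s\,v(\lambda)<\frac1k,$$
then $\zeta_s$ is carried by $\{\rho=\rho_s\}$. In particular, $(\ast)$ holds if $v(\lambda)>0$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm-fano} and of cases (c), (d), (e)}

Let $\lambda$ be the eigenvalue in Theorem~\ref{thm-fano}, and let $\K$ be the completion of $\Q(\lambda)$ at a prime dividing $\lambda$. Since $\lambda$ is simple, its eigenspace is a direct factor of $QH_{2n}(\K)$, spanned by a simple idempotent. Fano manifolds are simply connected, so Theorem~\ref{thm-cont} and Proposition~\ref{prop-divisor} apply. This proves Theorem~\ref{thm-fano}.

The manifolds in (c) and (d) have torsion-free homology. For $G/P$, the spectral radius of quantum multiplication by $c_1$ is a simple positive eigenvalue \cite{CL}. If the index $N$ is at least three, take for $D$ a smooth divisor in the very ample class $2h$.

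Now consider a complete intersection of degrees $d_i\ge2$ and index $N\ge2$. Projective spaces and the quadric surface are toric, so we may assume that there is at least one equation and that $n\ge3$. Then $(\prod d_i^{d_i})^{1/N}$ is a simple eigenvalue of the hyperplane class \cite{Gi,Ke}. It is not a unit, and we take a hyperplane section for $D$.

For (e), let $\K,b,e$ satisfy $(\ast)$ on $M_1$. After enlarging $\K$, there is a simple idempotent $e_2$ on $M_2$ for the trivial character. A simple idempotent kills the odd homology. Otherwise, by Poincar\'e duality, it would be a product $a*a'$ of odd classes, and its square would vanish. Hence $e\otimes e_2$ is simple.

For a function $F$ on $M_1$, tensoring cycles gives $c_s(e\otimes e_2,F\circ\mathrm{pr})\le c_s(e,F)+c_s(e_2,0)$. Applied to large multiples of $\pm F$, this yields $\zeta_s(F\circ\mathrm{pr})=\zeta_s(F)$. So $(\ast)$ holds on the product, with the sets $X_s\times M_2$.

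\subsection{Toric manifolds}\label{sec-toric}

Let the moment polytope be $\{l_j:=\langle v_j,\cdot\rangle+\kappa\ge0\}$, with toric divisors $D_j$. Number them so that $D_1$ has maximal anticanonical degree and $D_1,\dots,D_n$ meet at a fixed point. Take $v_1,\dots,v_n$ as the standard basis, and let $z_1,\dots,z_n$ be the affine coordinates at that point.

For $j>n$, the function $P=z_1\cdots z_n$ has a pole of order $m_j=-\langle v_j,(1,\dots,1)\rangle$ along $D_j$. Here $m_j\ge0$, because $l_j=\kappa(1+m_j)$ is positive at the vertex. For $c\ne0$, let $D$ be the zero divisor of $P-c$. Then
$$[D]=\sum_{i\le n}[D_i]=\sum_{j>n}m_j[D_j].$$

We use a torus of Chekanov type. Such tori and their potentials appear in \cite{Au,PT}. Since we need the individual disc classes, we give a proof in Section~\ref{sec-chekanov}.

\begin{lemma}\label{lem-discs}
Let $\eps>0$ be small. For a suitable $c$ there is a monotone torus $L\subset\{l_1=\dots=l_n<\kappa+\eps\}$, disjoint from $D$ and from all $D_j$, with the following properties. The boundary of a class in $H_2(M,L)$ is a linear function of its intersection numbers with these divisors. The Maslov two discs through a generic point all count with the same sign, and they are:
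\begin{itemize}
\item one disc $\beta_0$ which meets $D$ once and misses all $D_j$;
\item for each $j>n$ and each map $\sigma:\{1,\dots,m_j\}\to\{1,\dots,n\}$, one disc which meets $D_j$ once, meets $D_i$ exactly $|\sigma^{-1}(i)|$ times for $i\le n$, and misses the other divisors.
\end{itemize}
\end{lemma}

\noindent{\bf Choice of $p$ and $b$.} We claim that, for some prime $p$, there is $\bar Y\in H_2(M;\overline{\F}_p)$ with $\bar Y\cdot D=0$ and $\bar Y\cdot D_j\ne0$ for all $j$. Each class $[D_j]$ is primitive. Since $n\ge2$, the degree of $D$ exceeds that of every $D_j$. So if $[D]$ is proportional to some $[D_j]$, the ratio is an integer greater than $1$, and any prime dividing it works. Otherwise no $[D_j]$ is proportional to $[D]$ modulo a large prime, and such a prime works.

Lift $\bar Y$ to $Y\in H_2(M;\cO)$, where $\K$ is a suitable finite extension of $\Q_p$. Put
$$y_j=Y\cdot D_j\in\cO^\times,\qquad y_0=Y\cdot D,\qquad b(A)=\prod_jy_j^{A\cdot D_j}.$$
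The algebraic map $Y\mapsto b$ is dominant. Indeed, its logarithmic differential is the form $\sum_j(A\cdot D_j)(A'\cdot D_j)/y_j$, which is positive definite at a real class with all $y_j>0$. Such a class exists because the origin is an interior point of the convex hull of the $v_j$.

The quantum homology of a toric Fano manifold is semisimple for generic $b$ \cite{OT}, and the lifts $Y$ are Zariski dense. So we may assume that $QH_{2n}(\K)$ is semisimple and that $0<v(y_0)<\infty$. After enlarging $\K$, the unit is a sum of simple idempotents.

\medskip
\noindent{\bf The critical character.} Define
$$y(\beta)=y_0^{\beta\cdot D}\prod_{i\le n}(y_i/y_0)^{\beta\cdot D_i}\prod_{j>n}y_j^{\beta\cdot D_j}.$$
This character induces $b$ on $H_2(M;\Z)$. We have $\sum_{i\le n}y_i=y_0=\sum_{j>n}m_jy_j$. So Lemma~\ref{lem-discs} and the multinomial formula give, up to the common sign and for $i\le n<j$,
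$$\Omega(y)\cdot D=y_0,\qquad\Omega(y)\cdot D_j=y_j,\qquad\Omega(y)\cdot D_i=\frac{y_i}{y_0}\sum_{j>n}m_jy_j=y_i.$$
These are the intersection numbers of the absolute class $Y$. Hence $\partial\Omega(y)=0$ and $HF(L,y)\ne0$, so some simple idempotent acts non-trivially on $HF(L,y)$. Since $y(\beta_0)=y_0$ is not a unit, Proposition~\ref{prop-torus} proves case (a).

For $\CP^n$ we have $\kappa=1/(n+1)$, and $L$ lies in the ball $\{l_1+\dots+l_n<n(\kappa+\eps)\}$. The functions $F_i$ used after $(\ast)$ can be supported near $L$. This proves Theorem~\ref{thm-cpn}.

\subsection{Four-manifolds}

A monotone four-manifold is symplectomorphic to a del Pezzo surface (see \cite{Sa}). Those of degree $d\ge6$ are toric. For $d\le5$, Pascaleff and Tonkonog \cite[Table 1 and Theorem 4.25]{PT} construct monotone tori whose potentials, as functions of a local system $(x_1,x_2)$, are listed below. In each case we record a critical point and its critical value, with $\tau=(1+\sqrt5)/2$.
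$$\begin{array}{c|c|c|c}
d&W&\text{point}&\text{value}\\ \hline
5&(1+x_1+x_2)(1+x_1^{-1})(1+x_2^{-1})-3&(\tau,\tau)&5\tau\\
4&(1+x_1)^2(1+x_2)^2/(x_1x_2)-4&(1,1)&12\\
3&(1+x_1+x_2)^3/(x_1x_2)-6&(1,1)&21\\
2&(1+x_1+x_2)^4/(x_1x_2)-12&(1/2,1/2)&52\\
1&(1+x_1+x_2)^6/(x_1x_2^2)-60&(1/3,2/3)&372
\end{array}$$
The last column is the spectral radius of quantum multiplication by $c_1$, and it is a simple eigenvalue \cite{BM,HKLY}. Take $b=1$ and $\K=\Q_2(\sqrt5)$, and let $e$ be the idempotent of this eigenvalue. It acts as the identity on $HF(L,y)$ whenever $y$ is critical with this critical value.

For $d=1,2$ the listed point has a coordinate which is not a $2$-adic unit, so Proposition~\ref{prop-torus} applies.

For $d=3,4,5$ the coordinates are units, and we mutate once. By the wall-crossing theorem of \cite{PT}, mutation along a direction of the seed gives another monotone torus. Its potential is obtained by the birational change of variables which fixes a primitive monomial $z$ and multiplies a complementary monomial by $(1+z)^{\pm1}$. The seeds contain the directions with $z^{\pm1}=x_1/x_2$ for $d=3,5$, and with $z^{\pm1}=x_1$ for $d=4$.

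At the listed points $1+z=2$. So the new potential has a critical point with the same critical value, and one of its coordinates is not a unit. Proposition~\ref{prop-torus} applies again. This completes the proof of Theorem~\ref{thm-main}. In cases (a) and (b), the tori $L_s$ give Corollary~\ref{cor-tori}.

\section{Discussion and open questions}\label{sec-open}

\subsection{Other manifolds}

\begin{question}
Is $\cQ(M)$ infinite-dimensional for every closed symplectic manifold? Is this true at least for every Fano manifold?
\end{question}

We have not settled either part. Our construction needs a simple idempotent, which does not exist on symplectically aspherical manifolds such as tori. When there is one, we also need a geometric reason for $\zeta_s$ to move with $s$. Theorem~\ref{thm-fano} supplies none in index one, for instance on a quartic threefold. By Proposition~\ref{prop-torus}, a monotone torus with a suitable critical point would be enough there.

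\subsection{The range of the continuity argument}

Lemma~\ref{lem-small} uses monotonicity to bound actions by degrees. It uses the topological assumptions to find a perfect Morse function. We do not know whether Theorem~\ref{thm-cont} holds without these hypotheses.

The neighborhood in the proof also shrinks as $s\to0$. So the argument does not cover the value $s=0$, which corresponds to ordinary Floer theory in characteristic zero.

\section{Proofs of the localization results}\label{sec-proofs}

\subsection{Proof of Proposition~\ref{prop-torus}}

We combine the usual heaviness argument \cite{BC,EP09,FOOO} with Fukaya's trick \cite{Fu}.

Fix generic data, including an almost complex structure $J$, for the pearl complex of $L$. A configuration of discs of total class $\beta$ is counted with weight $y(\beta)q^{-\Mas(\beta)/2}$. Put the norm $\ell_s(\sum\alpha_iq^{j_i}x_i)=\max(j_i\kappa-s\,v(\alpha_i))$ on each degree of this complex. The class $e\cdot1_L$ is non-zero, so the levels of its representatives are bounded below by a constant $C_0$.

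For small $s$, choose a diffeomorphism $\psi$ with $\psi(L)=L_s$, so $C^1$-close to the identity that $J'=\psi_*J$ is tamed by $\omega$. Transport all the data by $\psi$. The pearl complex of $(L_s,J')$ and its quantum module structure are then those of $(L,J)$. In particular, every non-constant $J'$-disc on $L_s$ has Maslov index at least two. By the definition of $L_s$, the weight of a class $\beta$ has level
\begin{equation}\label{eq-weight}
-\kappa\Mas(\beta)/2-s\,v(y(\beta))=-\omega(\psi_*\beta).
\end{equation}

Let $H$ be non-degenerate, and consider the closed-open map $\Phi$ from $CF(H;\K)$ to the pearl complex. It counts pearly configurations in which one disc is replaced by a Floer half-cylinder with boundary on $L_s$, asymptotic to a given orbit. On the half-cylinder we use a generic domain-dependent tame structure, equal to $J'$ near the boundary.

The construction for monotone Lagrangians \cite{BC,Za} uses monotonicity in two ways. The first is to control bubbling in a fixed homology class. This only requires that discs have Maslov index at least two and that spheres have positive Chern number, and both hold here. The second is to make the sums finite. Here, by Gromov compactness and \eqref{eq-weight}, only finitely many contributing classes have $v(y(\beta))$ below a given bound. So the sums converge in $\K$.

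The same two remarks apply to the standard homotopy between $\Phi\circ\mathrm{PSS}$ and $a\mapsto a\cdot1_L$. Hence $\Phi$ is a chain map which sends cycles representing $e$ to cycles representing $e\cdot1_L$.

Suppose that a configuration contributes to $\Phi(\bar x)$, and that together with the capping it has class $\psi_*\beta$. Its energy is non-negative, which gives
$$-\omega(\psi_*\beta)\le\cA(\bar x)-\int_0^1\min_{L_s}H_t\,dt.$$
By \eqref{eq-weight}, $\ell_s(\Phi z)\le\ell_s(z)-\int\min_{L_s}H_t\,dt$ for every chain $z$. Thus $c_s(e,H)\ge C_0+\int\min_{L_s}H_t\,dt$, and so $\zeta_s(F)\ge\min_{L_s}F$. Apply this to $F$ and to $-F$. \qed

\subsection{Proof of Proposition~\ref{prop-divisor}}

The divisor $D$ is Fano by adjunction, hence connected and simply connected. Its homology is torsion-free, by the Lefschetz theorem and Poincar\'e duality. Let $i:D\to M$ be the inclusion.

Fix $0<r<r'<1/k$. Let $K=\chi(\rho)$, where $\chi$ is smooth, $\chi(\rho)=\rho$ on $[0,r]$, $\chi''<0$ on $(r,r')$, and $\chi$ is constant beyond $r'$. We shall prove that
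\begin{equation}\label{eq-goal}
\min(r,\rho_s)\le\zeta_s(K)\le\min(r',\rho_s).
\end{equation}

This suffices. Letting $r'\to r$, we get $\zeta_s(\min(\rho,r))=\min(\rho_s,r)$ for all $r$. By linearity and continuity, $\zeta_s(\varphi\circ\rho)=\varphi(\rho_s)$ for every continuous $\varphi$. Monotonicity of $\zeta_s$ then shows that it is carried by $\{\rho=\rho_s\}$.

Let $t>0$ be a non-integer and put $m=\lceil t\rceil$. The one-periodic orbits of $tK$ are of two kinds. The points of $D$ give actions in $\kappa\Z$. The \emph{outer} orbits lie on the sets $\{t\chi'=j\}$, $0\le j<m$, and give the actions
$$\max_\rho\big(t\chi(\rho)-j\rho\big)+\kappa\Z.$$
As $t$ varies in $(m-1,m)$, the outer actions increase with speed between $r$ and $r'$. The set $\Sigma_t$ of all actions is discrete and $\kappa$-periodic.

Call $t$ \emph{generic} if none of the Hamiltonians $(jt/m)K$, $1\le j\le m$, has an outer action in $\kappa\Z$. This excludes only countably many $t$. For generic $t$ and small $\eps$, the group $HF^{(-\eps,\eps)}(tK;\cO)$ is the local Floer homology of $D$ (see \cite{GG,Po} for local Floer homology).

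\begin{lemma}\label{lem-local}
For generic $t$ and small $\eps$ one has
$$HF_*^{(-\eps,\eps)}(tK;\cO)\cong H_{*+2m-2}(D;\cO),$$
in such a way that each $\sigma\in H_*(D;\cO)$ lifts to a class in $HF^{<\eps}(tK;\cO)$ whose image in $QH$ is $\pm\,i_*\sigma*[D]^{m-1}$.
\end{lemma}

\begin{proof}
First let $t<1$. We work in the direct summand spanned over $\cO$ by the capped orbits, without extra powers of $q$. For a very small $t_0>0$, the filtered Floer homology of $t_0K$ is computed by Morse theory, and the statement is clear.

Sphere areas are integers and $r'<1$. For $t_0\le t'\le t$, the actions of $t'K$ in this summand lie in $\{0,t'\max K\}+\Z$. So they never equal $\pm\eps$ if $\eps$ is small. Continuation therefore identifies the groups $HF^{<\eps}$ and $HF^{(-\eps,\eps)}$ of $t_0K$ with those of $tK$, compatibly with the maps between them and to $QH$. This proves the case $m=1$.

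In general, write $t/m=1-\delta$, so that $0<m\delta<1$. Let $x_\sigma\in HF^{<\eps/m}((1-\delta)K;\cO)$ be the lift of $\sigma$ just constructed. The product $x_\sigma\,x_{[D]}^{m-1}$ lies in $HF^{<\eps}(tK;\cO)$ and represents $i_*\sigma*[D]^{m-1}$. Its image in $HF^{(-\eps,\eps)}$ counts pairs of pants of small energy. These stay near $D$, so the image is the product in local Floer homology.

Near $D$ we have $j(1-\delta)K=j\rho-j\delta\rho$, and $\rho$ generates a circle action. A gauge transformation by this action turns the Hamiltonians into $-j\delta\rho$, $1\le j\le m$. It shifts degrees by $2j$ and preserves the local products up to sign. We may now shrink $\delta$, since $D$ remains isolated as long as $0<m\delta<1$.

For small $\delta$, Morse theory identifies each local group with $H_*(E,\partial E)\cong H^{2n-*}(D)$, where $E$ is a small disc bundle. It identifies the product with the cup product. The class $x_{[D]}$ generates the top degree, so it corresponds to $\pm1\in H^0(D)$. Hence multiplication by $x_{[D]}^{m-1}$ is an isomorphism of local groups, and the lemma follows.
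\end{proof}

\noindent{\bf The upper bound.} For generic $t<1$ the lemma gives $c_s(q[D],tK)\le\kappa$. Since $e*(q[D])^j=\lambda^je$, properties (1) and (4) give
$$c_s(e,jtK)-js\,v(\lambda)\le c_s(e,0)+j\kappa.$$
Thus $t\,\zeta_s(K)\le\rho_s$, and we let $t\to1$. The bound $\zeta_s(K)\le r'$ holds because $K\le r'$.

\medskip
\noindent{\bf The lower bound.} Put
$$\Lambda(t)=\inf\{c_s(a,tK):a\in QH_{2n}(\K),\ \theta(a)=1\}\le c_s(e,tK).$$
This is finite, because $\theta$ is a linear form on a finite-dimensional normed space. It is Lipschitz in $t$ by (2). We claim that if $t>1$ is generic and $\Lambda(t)<(t-1)\rho_s$, then
\begin{equation}\label{eq-slope}
\Lambda(t-\delta)\le\Lambda(t)-\delta r\qquad\text{for all small }\delta>0.
\end{equation}
Granting this, $\Lambda'\ge r$ almost everywhere on the set where $t>1$ and $\Lambda(t)<(t-1)\rho_s$. It follows that $\Lambda(t)\ge(t-1)\min(r,\rho_s)-C$ for a constant $C$, which completes the proof of \eqref{eq-goal}.

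To prove the claim, let $g>0$ be the minimal distance between distinct points of $\Sigma_t$. Fix $\delta$ with $\delta r'<g/2$ and $t-\delta>m-1$. Let $\eps$ be much smaller than $\delta$. Choose a non-degenerate perturbation $H$ of $tK$ within $\eps$ of $tK$, whose actions lie within $\eps$ of $\Sigma_t$. Choose a cycle $z\in CF_{2n}(H;\K)$ with $\theta([z])=1$ and $\ell_s(z)\le\Lambda(t)+O(\eps)$. We first remove the leading terms of $z$ on $D$, and then decrease $t$.

\medskip
\noindent\emph{Step 1.} Let $(C^j,\partial_0)$ be the subquotient complex over $\cO$ spanned by the generators of action within $\eps$ of $j\kappa$. Let $z_j$ be the component of $z$ in $C^j\otimes\K$. In the equation $\partial z=0$, the other contributions to $C^j$ come from generators of action at least $j\kappa+g-\eps$. So
$$\ell_s(\partial_0z_j)\le\Lambda(t)-g+O(\eps).$$

By Lemma~\ref{lem-local}, the homology of $C^j$ is free. Therefore $C^j=Z\oplus A\oplus\partial_0A$, where $\partial_0$ is injective on $A$, and $Z$ is spanned by any cycles representing a basis of the homology. By the same lemma, we may take these cycles to be the $C^j$-components of cycles $h_{j,l}\in CF(H;\cO)$ such that
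$$\cA(h_{j,l})\le j\kappa+\eps,\qquad[h_{j,l}]=\pm\,q^j\,i_*\sigma_{j,l}*[D]^{m-1}.$$
In degree $2n$ such a cycle occurs only if $j\ge m$, because $\deg\sigma_{j,l}\le2n-2$.

Write $z_j$ as the sum of three terms: the $C^j$-component of $\sum_l\alpha_{j,l}h_{j,l}$, a term $\partial_0w_j$ with $w_j\in A\otimes\K$, and a remainder in $A\otimes\K$. The decomposition of $C^j$ is defined over $\cO$. Hence each $\alpha_{j,l}h_{j,l}$ and each $w_j$ has level at most $\Lambda(t)+O(\eps)$. The remainder has the level of $\partial_0z_j$, up to $O(\eps)$. Put
$$z'=z-\sum_{j,l}\alpha_{j,l}h_{j,l}-\sum_j\partial w_j.$$
This cycle has level at most $\Lambda(t)+O(\eps)$. Its component in $\bigoplus_jC^j\otimes\K$ has level at most $\Lambda(t)-g+O(\eps)$.

\medskip
\noindent\emph{Step 2.} We check that $\theta([z'])$ is a unit. We have $v(\theta[h_{j,l}])\ge(m-1)v(\lambda)$, because $\theta$ takes integral values on integral classes. Also $s\,v(\alpha_{j,l})\ge j\kappa-\Lambda(t)-O(\eps)$ and $j\ge m$. Hence
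$$s\,v\big(\theta[\alpha_{j,l}h_{j,l}]\big)\ge\kappa+(m-1)\rho_s-\Lambda(t)-O(\eps)>0,$$
by the assumption on $\Lambda(t)$. So $\theta([z'])\in1+\varpi\cO$. Dividing $z'$ by this unit does not change any level.

\medskip
\noindent\emph{Step 3.} Apply the continuation map to a similar perturbation of $(t-\delta)K$. Since $K\ge0$, it raises actions by at most $O(\eps)$.

Consider a generator whose action is near an outer value $a\in\Sigma_t$. By the choice of $\delta$, the set $\Sigma_{t-\delta}$ has no point in $(a-\delta r,a+g/2)$. So this generator is sent to a chain over $\cO$ of action at most $a-\delta r+O(\eps)$. The image of $z'$ therefore has level at most
$$\max\big(\Lambda(t)-g,\ \Lambda(t)-\delta r\big)+O(\eps).$$
Letting $\eps\to0$ gives \eqref{eq-slope}. \qed

\subsection{Proof of Lemma~\ref{lem-discs}}\label{sec-chekanov}

The method is that of Auroux \cite{Au}.

\medskip
\noindent{\bf The torus.} Use the toric K\"ahler structure \cite{Ab} with symplectic potential
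$$\frac12\sum_{i\le n}l_i\log l_i+\sum_{j>n}\xi(l_j).$$
Here $\xi$ is convex, $\xi(l)-\frac12l\log l$ is smooth at $0$, and $\xi$ vanishes outside a small neighborhood of $0$. Near the set $\{l_1=\dots=l_n\le\kappa+\eps\}$, the coordinates $z_i$ are then Darboux coordinates, up to a common scale.

Let $T\cong T^{n-1}$ be the subtorus preserving $P$. The function $P$ identifies the quotient of this set by $T$ with a disc of reduced area $\kappa+\eps$. In its interior choose a smooth embedded loop $\Gamma$ which encloses area $\kappa$ and has $0$ in its exterior. Let $c$ be a point inside $\Gamma$, and put
$$L=\{|z_1|=\dots=|z_n|,\ P\in\Gamma\}.$$

The form $dz_1\wedge\dots\wedge dz_n/(P-c)$ has no zeros, and has simple poles along $Z=D+\sum_{j>n}D_j$. Contracting it with generators of $T$ gives a multiple of $dP/(P-c)$, whose phase has degree zero along $\Gamma$. Hence $\Mas(\beta)=2\beta\cdot Z$.

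The group $H_2(M,L)$ is generated by $H_2(M)$, a lift of the interior of $\Gamma$, and discs in $\C^n$ bounded by circles in the $T$-orbits. The lift has area $\kappa$ and Maslov index $2$. The last discs have area and Maslov index $0$. So $L$ is monotone.

The boundary of a class is determined by the winding numbers of the functions $z_i/z_n$ and $P-c$. These are linear combinations of its intersection numbers with $D$ and the $D_j$.

\medskip
\noindent{\bf The discs.} Choose a point of $L$ which lies on no rational curve of Chern number one. Such curves lie in a proper subvariety, so a generic point will do. A Maslov two disc $u$ through this point meets $Z$ once, transversally. Parametrize it so that $u(0)\in Z$ and $u(1)$ is the chosen point.

Each function $z_i\circ u$ has modulus $|P\circ u|^{1/n}$ on the boundary. A meromorphic function on the disc is determined by its divisor, its boundary modulus and its value at $1$, and all compatible data occur. So $u$ is determined by $P\circ u$ and by the divisors of the functions $z_i\circ u$.

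If $u(0)\in D$, then $P\circ u$ is the normalized conformal map onto the interior of $\Gamma$, and no $z_i\circ u$ vanishes. This gives the single disc $\beta_0$.

If $u(0)\in D_j$, then $P\circ u$ omits the value $c$, and its only pole is at $0$, of order $m_j$. For $m_j=0$ it is constant. For $m_j>0$ it equals $\Psi(w^{m_j})$, where $\Psi$ is the normalized conformal map onto the exterior of $\Gamma$ with $\Psi(0)=\infty$. In both cases it has $m_j$ simple zeros, none of them at $w=0$. The orders of the $z_i\circ u$ at $0$ are the coordinates of $v_j$. Each zero of $P\circ u$ belongs to exactly one $z_i\circ u$, and each assignment $\sigma$ gives exactly one disc.

\medskip
\noindent{\bf Regularity and signs.} For any of these discs put $\mathcal E=u^*TM(-\log Z)$. The generators of $T$ give $n-1$ pointwise independent holomorphic sections of $\mathcal E$, tangent to $L$ along the boundary. The quotient line bundle has Maslov index zero. So these sections extend to a holomorphic frame of $\mathcal E$ which is tangent to $L$ along the boundary. There it is homotopic to the standard framing of $L$.

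The quotient $u^*TM/\mathcal E$ is the complex normal line to $Z$ at $u(0)$. Hence $u$ is regular, and the space of parametrized discs is oriented at $u$ as $T_{u(1)}L\oplus\C$. The reparametrizations fixing $1$ account for the factor $\C$, through the complex linear map $du(0)$. So the evaluation map has the same local degree at every disc, as in Cho's computation \cite{Cho}. \qed

\end{document}
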